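\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}

\newcommand{\op}{\operatorname}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fc}{\mathfrak c}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\fD}{\mathfrak D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\tC}{\widetilde C}
\newcommand{\tU}{\widetilde U}
\newcommand{\tV}{\widetilde V}
\newcommand{\tK}{\widetilde K}
\newcommand{\tX}{\widetilde X}
\newcommand{\Hig}{\mathcal{H}\mathit{iggs}}
\newcommand{\cHig}{\check{\mathcal H}\mathit{iggs}}
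\newcommand{\Nm}{\op{Nm}}
\newcommand{\ord}{\op{ord}}
\newcommand{\rk}{\op{rk}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\rs}{\mathrm{rs}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\Wc}{W_{\mathrm{con}}}
\newcommand{\Wi}{W_{\mathrm{irr}}}

\begin{document}
\title{Langlands duality for Hitchin systems\\ over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}

In this paper we prove the Langlands duality of Hitchin systems in all characteristics, and we find the exact condition under which it holds for a generically \'etale cameral cover. The result has the following parts.

\begin{itemize}
\item Higgs bundles for a reductive group $G$ with values in $\fg^*$, and Higgs bundles for the dual group $\check G$ with values in $\check\fg$, have a common Hitchin base over the integers. No invariant form is chosen.
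\item A generically \'etale cameral cover has a discriminant and an Artin conductor. The two Hitchin fibers over it are dual commutative group stacks if and only if these have the same degree. The cover may be singular and wildly ramified.
\item This condition is open. On the locus it defines, the duality is canonical and holds in families over an arbitrary base scheme.
\item The locus is non-empty in every characteristic. This includes cases in which no cameral cover has simple ramification.
\item The duality induces an equivalence of derived categories and produces Hecke eigensheaves.
\end{itemize}

One case is special. If $\check G$ has a symplectic factor, then in characteristic $2$ its Lie algebra has no regular semisimple elements, and there are no generically \'etale covers. In Section~\ref{ss:other} we obtain the duality in this case too, by letting the Higgs fields take values in a different integral form of the Lie algebra.

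\medskip

Donagi and Pantev \cite{DP} proved the duality over $\mathbb C$ for cameral covers with simple ramification, after Hausel and Thaddeus \cite{HT} had treated $SL_n$. For $GL_n$ it is the classical autoduality of the Picard stack of a curve. Chen and Zhu \cite[Theorem~1.2.1]{CZ} gave an algebraic proof, for the same covers, over algebraically closed fields whose characteristic $p$ does not divide the order of the Weyl group $W$. This leaves out all $p\le n$ for $SL_n$ and all $p\le 7$ for $E_8$. Groechenig, Wyss and Ziegler \cite{GWZ} extended the result to quasi-split groups for large $p$. Recently Dhillon, Fedorov and Pantev \cite{DFP} proved a local duality for smooth cameral covers in characteristic zero, and they expect it to persist outside bad characteristics. Another line of work extends the Fourier--Mukai transform to singular Hitchin fibers \cite{Ar,AF,Li,To}. We do not pursue that direction.

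\subsection{Outline}

\subsubsection{The base}

Let $G$ be a split reductive group over $\Z$. Put $\Z_G=\Z[1/2]$ if $\check G$ has a direct factor $Sp_{2n}$ with $n\ge1$, and $\Z_G=\Z$ otherwise. Let $S$ be any $\Z_G$-scheme, and let $C\to S$ be a smooth proper curve with geometrically connected fibers of genus $g$. Let $L$ be a line bundle on $C$ with a chosen square root.

We write $\Hig$ for the stack of $G$-bundles $E$ with an everywhere regular section of $\fg^*_E\otimes L$. We write $\cHig$ for the stack of $\check G$-bundles $E$ with an everywhere regular section of $\check\fg_E\otimes L$. For $L=K_C$ the first is open in $T^*\op{Bun}_G$, and the second is open in the classical limit of the stack of $\check G$-local systems. Over the locus where the duality holds, regularity turns out to be automatic (Proposition~\ref{prop:allreg}).

In small characteristic the quotient $\check{\mathfrak t}/W$ does not determine the cameral cover. For instance, $-1\in W(E_8)$ acts trivially modulo $2$. In Section~\ref{s:base} we replace this quotient by a smooth stack $\fc$, which agrees with it once $|W|$ is inverted. Both Higgs stacks map to the stack $\cB$ of $L$-twisted maps $C\to\fc$. Their Hitchin sections identify them with commutative group stacks over $\cB$, the cameral Pryms $\cP$ and $\check\cP$. The square root of $L$ serves to define these sections, and it plays no part in the duality of the Pryms.

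\subsubsection{The fibers}

Let $\cB^\heartsuit\subset\cB$ be the open substack on which the cameral cover $\tC\to C$ is generically \'etale. A geometric point $b$ of $\cB^\heartsuit$ has a discriminant divisor $\Delta\subset C$ of degree $|\Phi|\deg L$, where $\Phi$ is the set of roots. Through the cover, the Galois group of the function field of $C$ acts on the cocharacter lattice $\Lambda$ of $G$. Let $\ff$ be the sum of the local Artin conductors of $\Lambda_\Q$, and put
\[
\delta(b)=\tfrac12(\deg\Delta-\ff).
\]
For $\check G=SL_n$ this is the $\delta$-invariant of the spectral curve. Its local terms are familiar from the dimension formula for affine Springer fibers \cite{Be,Chi}.

\begin{thm}\label{thm:A}
Let $b$ be a geometric point of $\cB^\heartsuit$. Then $\delta(b)\ge0$, and the commutative group stacks $\Hig_b$ and $(\cHig_b)^D$ are isomorphic if and only if $\delta(b)=0$. The points with $\delta=0$ form an open substack $\cB^\ab$, over which $\Hig$ and $\cHig$ are Beilinson $1$-motives.
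\end{thm}

If $p\nmid|W|$ and $\Delta$ is reduced, then each branch point contributes $1$ to both $\deg\Delta$ and $\ff$. So $\cB^\ab$ contains the loci treated in \cite{DP,CZ}.

\subsubsection{Duality in families}

The norm from $\tC$ to $C$ turns a $T$-bundle on $\tC$ into an object of $\cP$. In the other direction, an object $\check E$ of $\check\cP$ gives a $\check T$-bundle $\iota\check E$ on $\tC$. Let $\lambda\in\Lambda$ and let $y$ be a smooth point of $\tC$. As in \cite{DP}, the Hecke operator $\mathsf{Trans}^{\lambda,y}$ translates $\cP$ by $\Nm\lambda(\cO(y))$. The operator $\mathsf{Tens}^{\lambda,y}$ multiplies $\check\cP^D$ by the line bundle $\check E\mapsto\lambda(\iota\check E)|_y$. Our main result is the following.

\begin{thm}\label{thm:B}
Over $\cB^\ab$ there is a canonical isomorphism of commutative group stacks
\[
\Hig\ \xrightarrow{\ \cong\ }\ (\cHig)^D .
\]
It commutes with every base change, and it intertwines $\mathsf{Trans}^{\lambda,y}$ with $\mathsf{Tens}^{\lambda,y}$.
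\end{thm}

We prove Theorems~\ref{thm:A} and~\ref{thm:B} in Sections~\ref{s:prym} and~\ref{s:duality}. The argument is algebraic and does not use the duality theorems of \cite{DP,CZ}.

\subsubsection{Existence of dual fibers}

In small characteristic one has to go beyond simple ramification. For $\check G=SL_3$ and $p=3$, the spectral curve $y^3+a_2y+a_3=0$ has discriminant $-a_2^3$, so all its ramification is total. For $\check G=SO_{2n}$ and $p=2$, the roots $\epsilon_i-\epsilon_j$ and $\epsilon_i+\epsilon_j$ vanish at the same points. In these cases no cover has simple ramification once $\deg L>0$. Nevertheless we have:

\begin{thm}\label{thm:C}
Let $S=\op{Spec}k$, where $k$ is any algebraically closed field over $\Z_G$. Suppose that $L$ is very ample, or that $L=K_C$ and $g\ge2$. Then $\cB^\ab$ is non-empty.
\end{thm}

\subsubsection{Derived categories and Hecke eigensheaves}

Theorem~\ref{thm:B} provides a Poincar\'e line bundle on $\Hig\times_\cB\cHig$ over $\cB^\ab$.

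\begin{thm}\label{thm:D}
Over $\cB^\ab$, and after any base change, the Poincar\'e bundle induces an equivalence $D_{\mathrm{qc}}(\cHig)\cong D_{\mathrm{qc}}(\Hig)$. For $\check E\in\cHig_b$, its restriction $\mathcal L_{\check E}$ to $\Hig_b$ satisfies
\[
(\mathsf{Trans}^{\lambda})^*\mathcal L_{\check E}\cong\mathcal L_{\check E}\boxtimes\lambda(\iota\check E)
\qquad\text{on }\Hig_b\times\tC^{\mathrm{sm}} .
\]
\end{thm}

Theorems~\ref{thm:C} and~\ref{thm:D} are proved in Section~\ref{s:ext}.

\subsection{Open problems and loose ends}

Theorem~\ref{thm:A} says nothing about covers that are not generically \'etale. When $\delta>0$ it rules out a duality of group stacks, but the compactified fibers may still be derived equivalent. We do not prove this. It would also be interesting to use Theorem~\ref{thm:B} to extend the geometric Langlands correspondence of \cite{CZ} to the primes dividing $|W|$.

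\subsection{Review and notation}\label{ss:notation}

Fix a maximal torus $T$ of rank $r$ and opposite Borel subgroups $B=TN$ and $B^-=TN^-$. Objects attached to the dual side carry a check. In order to treat the pairs $(G,\fg^*)$ and $(\check G,\check\fg)$ together, we write $(G,V)$ for either of them. We use only three properties of the module $V$.
\begin{itemize}
\item[(V1)] Its weight decomposition is $V=V_0\oplus\bigoplus_{\alpha\in\Phi}\Z e_\alpha$.
\item[(V2)] There is a root datum with roots $d_\alpha\in V_0^*$ and coroots $h_\alpha\in V_0$ such that the reflections and the root subgroups act on $v\in V_0$ by
\[
s_\alpha v=v-d_\alpha(v)h_\alpha,\qquad u_\alpha(c)v=v+c\,d_\alpha(v)e_\alpha .
\]
\item[(V3)] Up to trivial summands, $V_\Q$ is the adjoint representation.
\end{itemize}
The two pairs give the same root datum in (V2). Indeed $V_0=\mathfrak t^*=\check{\mathfrak t}$, and the $d_\alpha$ are the roots of $\check G$. Such a root is primitive unless it is a long root of a symplectic factor, when it is twice a primitive vector. We work over $\Z_G$, so no $d_\alpha$ vanishes identically in any residue characteristic.

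Torsors and the word ``locally'' refer to the fppf topology. The dual of a commutative group stack $\mathcal X$ is $\mathcal X^D=\mathcal Hom(\mathcal X,B\Gm)$. A \emph{Beilinson $1$-motive} is a commutative group stack that is locally of the form $BZ\times A\times\Gamma$. Here $Z$ is diagonalizable of finite type, $A$ is an abelian scheme, and $\Gamma$ is a finitely generated abelian group. Its dual is locally $X^*(Z)\times A^D\times B\Gamma^\wedge$, where $\Gamma^\wedge=\op{Hom}(\Gamma,\Gm)$. A homomorphism of Beilinson $1$-motives is an isomorphism if it is one on each of the three pieces. Over a connected regular base this can be tested at the geometric generic point \cite[I.2.7]{FC}.

We will use the following consequence of the theorems of Tsen and Lang \cite[Chapters~IX,~X]{Se}. Let $k$ be algebraically closed, and let $K$ be $k((t))$ or the function field of a curve over $k$.
\begin{itemize}
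\item[(T)] Every torsor under a $K$-torus is trivial. If $\tK/K$ is a Galois algebra with group $W$, then the norm $T(\tK)\to T(\tK)^W$ is surjective.
\end{itemize}

\section{The Hitchin base and the regular centralizer}\label{s:base}

This section sets up the abelianization of \cite{DG,Ng} over $\Z_G$. Integral versions with restrictions on the primes appear in \cite{Ri,BC}, and centralizers inside a Borel subgroup are studied over $\Z$ in \cite{YZ}.

Grade $V$ by the height of the weights. Let $e$ be the sum of the $e_\alpha$ over the simple roots, and let $\cS=e+V_{\le0}$ be Kostant's affine subspace. The action
\begin{equation}\label{eq:contract}
z*x=z^2\,(2\rho^\vee)(z)^{-1}x
\end{equation}
of $\Gm$ contracts $\cS$ to $e$. The space $\tV=G\times^BV_{\ge0}$ has a proper map $\mu:\tV\to V$ and a smooth map $\nu:\tV\to V_0$. We call $x\in V$ \emph{regular} if $\mu^{-1}(x)$ is finite. Over $\Q$ this is the usual notion. Put $\tV^\reg=\mu^{-1}(V^\reg)$, and let $V_0^\rs$ be the complement of the divisors $D_\alpha=\{d_\alpha=0\}$. The next proposition is proved in the Appendix.

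\begin{prop}\label{prop:reg}
\begin{itemize}
\item[(i)] The map $\mu$ is finite and flat of degree $|W|$ over $V^\reg$. The open set $\nu^{-1}(V_0^\rs)\cong G/T\times V_0^\rs$ is the preimage of an open subset of $V^\reg$, and is a $W$-torsor over it.
\item[(ii)] We have $\cS\subset V^\reg$ and $\mu^{-1}(\cS)=N^-\times(e+V_0)$.
\item[(iii)] The map $B\times V_0\to V_{\ge0}\cap V^\reg$, $(b,v)\mapsto b(e+v)$, is faithfully flat.
\end{itemize}
\end{prop}

Define the smooth stack $\fc=[\cS/N^-]$. It has a tautological map $\kappa:\fc\to[V^\reg/G]$. By (i) and (ii), the map $v\mapsto e+v$ is a finite flat cover $\pi:V_0\to\fc$, and it is a $W$-torsor over an open substack $\fc^\rs=[V_0^\rs/W]$. For $X\to\fc$ we write $\tX=X\times_\fc V_0$, and we keep the name $D_\alpha$ for the induced subscheme of $\tX$.

We quote two facts from characteristic zero \cite{Ko63,Ko78}, \cite[Theorem~11.6]{DG}, \cite[\S\S1.10,~2.4]{Ng}.
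\begin{itemize}
\item[(Q1)] Over $\Q$ we have $\fc=V_0/W$ and $\tV^\reg=V^\reg\times_\fc V_0$. The function $\prod_{\alpha\in\Phi}d_\alpha$ defines a reduced divisor in $\fc$.
\item[(Q2)] Over $\Q$, the $X$-points of the regular centralizer are the $W$-equivariant maps $f:\tX\to T$ such that $\alpha(f)=1$ on $D_\alpha$ for all $\alpha$.
\end{itemize}
The following observation lets us pass from $\Q$ to $\Z_G$.

\begin{lem}\label{lem:glue}
Let $H\subset X$ be an effective Cartier divisor, with $X$ and $H$ flat over $\Z$, and let $Y\to X$ be affine. Then compatible sections of $Y$ over $X_\Q$ and over $X-H$ come from a unique section over $X$.
\end{lem}
\begin{proof}
It suffices to extend functions. Let $X=\op{Spec}R$ and $H=\{h=0\}$. If $a/h^n$ lies in $R_\Q$, then $a$ is a torsion element of $R/h^nR$. This group is torsion free, so $a\in h^nR$.
\end{proof}

The lemma applies to every scheme that is flat over $V_0$, with $H=\sum D_\alpha$. Identities between the maps obtained in this way can be checked over $\Q$.

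\begin{prop}\label{prop:J}
\begin{itemize}
\item[(a)] The stack $\fc$ and the cover $\pi$ depend only on the root datum in \textup{(V2)}. Scaling on $V_0$ descends to $\fc$. The function $\prod_{\alpha\in\Phi}d_\alpha$ defines a divisor $\fD\subset\fc$, flat over $\Z$, with complement $\fc^\rs$. The group $W$ acts on each cover $\tX\to X$, transitively on geometric fibers, and $s_\alpha$ is the identity on $D_\alpha$.
\item[(b)] There is a $\Gm$-equivariant map $\chi:[V^\reg/G]\to\fc$ with section $\kappa$. It is a gerbe under a flat affine commutative group scheme $J$ of finite presentation.
\item[(c)] There are homomorphisms $\iota:J\to\pi_*T$ and $\Nm:\pi_*T\to J$ with $\Nm\circ\,\iota=|W|$ and $\iota\circ\Nm=\prod_{w\in W}w$. Every $\iota f$ satisfies the conditions in \textup{(Q2)}. Over $\fc^\rs$ and over $\Q$, the map $\iota$ identifies $J$ with the group defined by these conditions.
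\end{itemize}
\end{prop}
\begin{proof}
(a) We have $\fc=[V_0/R]$ for the finite flat groupoid $R=V_0\times_\fc V_0$. Over $V_0^\rs$ this groupoid is $W\times V_0^\rs$, and over $\Q$ it is $V_0\times_{V_0/W}V_0$. By Lemma~\ref{lem:glue} these properties determine $R$. The lemma also provides the scaling action on $R$ and the map $W\times V_0\to R$. The two pullbacks of $\prod d_\alpha$ to $R$ agree, so this function descends.

The last two claims can be checked for $X=\cS$. This scheme is normal, so it is the quotient of its cover by $W$. The divisor $D_\alpha$ of that cover is flat over $\Z$, and $s_\alpha$ is the identity on it over $\Q$.

(b) By (Q1), Proposition~\ref{prop:reg}(i) and Lemma~\ref{lem:glue}, we have
\[
\tV^\reg\times_V\tV^\reg\cong\tV^\reg\times_{V_0}R .
\]
So $\nu$ is a cartesian map of groupoids, invariant under $G$ and equivariant under $\Gm$. It descends to a map $\chi$. The composite $\chi\kappa$ is the identity, since it induces the identity of $R$.

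The pullback of $\chi$ to $V_0$ is $[(V_{\ge0}\cap V^\reg)/B]\to V_0$. By Proposition~\ref{prop:reg}(iii), this is the classifying stack of the group scheme $\{(b,v):b(e+v)=e+v\}$, and that group scheme is flat. It is commutative because over $V_0^\rs$ it projects isomorphically to $T$. Hence $\chi$ is a gerbe, and we take for $J$ the group of automorphisms of $\kappa$ over $\fc$.

(c) The projection $\pi^*J\to B\to T$ defines $\iota$. Its properties over $\fc^\rs$ follow from $\nu^{-1}(V_0^\rs)=G/T\times V_0^\rs$, and over $\Q$ they are (Q2). The conditions on $\iota f$ then hold everywhere, because $\pi^*J$ and its restriction to $D_\alpha$ are flat over $\Z$. The product $\prod_ww(f)$ always satisfies these conditions. This defines $\Nm$ over $\fc^\rs$ and over $\Q$. Since $\pi_*T$ is smooth over $\fc$, Lemma~\ref{lem:glue} extends it.
\end{proof}

The uniqueness of $R$ also shows that $\fc=V_0/W$ after inverting $|W|$, and that $\fc$ is the space of characteristic polynomials when $\check G=SL_n$. At bad primes we do not claim that $J$ is smooth.

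All these objects descend to $[\fc/\Gm]$. The \emph{Hitchin base} $\cB$ is the stack of maps $C\to[\fc/\Gm]$ that lift the map to $B\Gm$ defined by $L$. It is algebraic by \cite[Theorem~1.2]{HR}. That theorem says that maps from a proper flat finitely presented source form a quasi-separated algebraic stack, locally of finite presentation, whenever the target is such a stack and has affine stabilizers.

By (a), the base $\cB$ is the same on the two sides. A point of $\cB$ pulls $\pi$, $\fD$ and $J$ back to a cover $\pi:\tC\to C$, a subscheme $\Delta\subset C$ and a group scheme $J$ on $C$. Let $\cP$ be the stack of $J$-torsors on $C$. The map $\chi$ gives the Hitchin map $\Hig\to\cB$. Twisting $\kappa$ by $L^{1/2}$ through the action \eqref{eq:contract} gives a section of it. By (b), this section identifies $\Hig$ with $\cP$. Likewise $\cHig\cong\check\cP$.

\section{The structure of a cameral Prym}\label{s:prym}

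\subsection{Lifting to characteristic zero}

We will lift cameral covers to characteristic zero, and for this we need the freedom to change $L$. Let $\fY$ be the smooth, non-separated stack obtained by gluing
\[
[\fc/\Gm]\quad\text{and}\quad[V_0/(W\times\Gm)]\qquad\text{along}\qquad[\fc^\rs/\Gm].
\]
On the second chart we take the tautological $W$-torsor as the cover $\pi$, we let $D_\alpha$ and $\fD$ be empty, and we put $J=(\pi_*T)^W$. The maps $\iota$ and $\Nm$ extend in the obvious way.

A \emph{cameral family} over a scheme $S$ is a curve $C/S$ with a map to $\fY$ that sends the generic point of every fiber into $[\fc^\rs/\Gm]$. Points of $\cB^\heartsuit$ are examples. In a cameral family, $\Delta$ and the $D_\alpha$ are finite and flat over $S$, and $\tC$ has geometrically reduced fibers. Put $U=C-\Delta$ and $\tU=\pi^{-1}(U)$. We define $\cP$, $\check\cP$ and $\delta$ as before. The number $\delta$ is the same on the two sides, because $\Lambda_\Q$ is self-dual.

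A cameral family over an algebraically closed field of characteristic zero is \emph{simple} if $\Delta$ is reduced. Then $\tC$ is smooth. Each point of $\tC$ over $\Delta$ lies on exactly one divisor $D_{\pm\alpha}$ and has stabilizer $\{1,s_\alpha\}$. A family is \emph{generic} if $S$ is connected and smooth over $\Z_G$, and the geometric generic fiber is simple.

\begin{lem}\label{lem:lift}
\'Etale locally on $S$, the data $(\pi,D_\alpha,\Delta,J,\check J,\iota,\Nm)$ of any cameral family are pulled back from a generic family.
\end{lem}
\begin{proof}
The tangent complex of $\fY$ over $B\Gm$ lies in degrees $-1$ and $0$. Pull it back to a geometric fiber $C_s$, and let $\cF$ be the cohomology sheaf in degree $0$. Suppose that a deformation of $(C_s,L)$ is given. The obstructions to deforming the map to $\fY$ lie in $H^1(\cF)$. If the value at a point $x$ is prescribed, they lie in $H^1(\cF(-x))$, which surjects onto $H^1(\cF)$.

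Choose, \'etale locally, a section $\sigma$ of $C$ that maps into $[\fc^\rs/\Gm]$. Near $\sigma$ our map consists of a $W$-torsor and an equivariant section of $V_0\otimes L$ on it. View the latter as a section of $V_0\otimes L(n\sigma)$. This defines a map from a neighborhood of $\sigma$ to the second chart, which agrees with the old map off $\sigma$. The new family has the same data as the old one, but $\cF$ has become $\cF(n\sigma)$. So we may assume that $H^1(\cF(-x))=0$ for all $x\in C_s$.

This condition defines an open substack of the stack of cameral families, which is algebraic by \cite{HR}. The substack is smooth over the stack of pairs $(C,L)$, hence over $\Z_G$. Its universal curve maps smoothly to $\fY$. By (Q1) the universal divisor $\Delta$ is therefore reduced over $\Q$, and so every connected smooth chart carries a generic family.
\end{proof}

\subsection{Stabilizers and dimensions}

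\'Etale locally on $S$, the curve $\tC$ is a disjoint union of curves with geometrically connected fibers, and $W$ permutes them transitively. Fix one of them, $\tC_1$, and let $\Wc$ be its stabilizer. At a geometric point of $S$, let $\Wi\subset\Wc$ be the stabilizer of an irreducible component of the fiber of $\tC_1$.

\begin{lem}\label{lem:aut}
The stack $\cP$ is algebraic and smooth over $S$. Its automorphism group $Z=\Gamma(C,J)$ is the subgroup of $T^{\Wc}$ on which $\alpha=1$ for every $\alpha$ such that $D_\alpha$ meets $\tC_1$. It is diagonalizable, with cocharacter lattice $\Lambda^{\Wc}$.
\end{lem}
\begin{proof}
We may assume that the family is generic. The stack $BJ$ is smooth over $C$, and $\cP$ is its stack of sections, so $\cP$ is algebraic by \cite{HR}. The degree $0$ cohomology of the tangent complex of $BJ$ is supported on $\Delta$, since $J$ is smooth over $U$. So its $H^1$ vanishes, and $\cP$ is smooth.

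Let $Z'$ be the subgroup in the statement. For any $S'\to S$, a section $f$ of $J$ over $C_{S'}$ is determined by its restriction to $U_{S'}$, hence by $\iota f$. The map $\iota f$ is constant along the fibers of $\tC_1$, because they are proper, connected and reduced. So $Z\subset Z'$ by Proposition~\ref{prop:J}(c). The same proposition gives a tautological section of $J$ on $Z'\times C$ over $\Q$ and away from $\Delta$. Lemma~\ref{lem:glue} extends it, so $Z=Z'$.

Finally, if $D_\alpha$ meets $\tC_1$ then $s_\alpha\in\Wc$, and so $\alpha$ vanishes on $\Lambda^{\Wc}$.
\end{proof}

Thus $\cP$ is a $Z$-gerbe over a smooth quasi-separated group algebraic space $P$. Let $P^0\subset P$ be the open subgroup formed by the identity components of the fibers.

\begin{lem}\label{lem:delta}
Consider a cameral family over an algebraically closed field. Let $A$ be the maximal abelian quotient of $P^0$, and let $\tC^\nu$ be the normalization of $\tC$. Then $\iota$ induces a map $A\to\op{Jac}(\tC^\nu)\otimes\Lambda$ with finite kernel, and
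\begin{equation}\label{eq:delta}
\delta=(\dim P-\dim A)+(\rk\Lambda^{\Wi}-\rk\Lambda^{\Wc}).
\end{equation}
Both terms on the right are non-negative.
\end{lem}
\begin{proof}
The maps $\iota$ and $\Nm$ relate $P^0$ and $\op{Pic}^0(\tC)\otimes\Lambda$, hence also their maximal abelian quotients. By Proposition~\ref{prop:J}(c), $\iota$ is an isogeny from $A$ onto the image of $\sum_w w$ in $\op{Jac}(\tC^\nu)\otimes\Lambda$. Weil's formula \cite[VI~\S4]{Se} states that $(H^*(\tC^\nu,\Q_\ell)\otimes\Lambda)^W$ has Euler characteristic $r(2-2g)-\ff$. Therefore
\begin{equation}\label{eq:dimA}
\dim A-\rk\Lambda^{\Wi}=r(g-1)+\tfrac12\ff .
\end{equation}

Suppose that the family is simple. Then $\Wi=\Wc$ and $\ff=\deg\Delta$. The kernel of $\iota:P^0\to\op{Jac}(\tC)\otimes\Lambda$ is killed by $|W|$, so it is finite and $P^0=A$. Hence
\begin{equation}\label{eq:dimP}
\dim P-\rk\Lambda^{\Wc}=r(g-1)+\tfrac12\deg\Delta .
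\end{equation}
Every term of \eqref{eq:dimP} is locally constant in families. By Lemma~\ref{lem:lift} it therefore holds for all cameral families. Now subtract \eqref{eq:dimA}.
\end{proof}

\subsection{Components and the Abel--Jacobi map}

By a \emph{divisor} we will mean a formal sum $D=\sum\lambda_iy_i$, with $\lambda_i\in\Lambda$ and $y_i\in\tU(S)$. Its support $|D|\subset C$ is the union of the $\pi(y_i)$. It defines a $T$-bundle $\cO(D)=\bigotimes\lambda_i(\cO(y_i))$ on $\tC$. It also defines a $J$-torsor $\cO_J(D)=\Nm\cO(D)$, which has a canonical section off $|D|$.

A \emph{presentation} $s$ of a $J$-torsor $E$ is a divisor $D$ together with an isomorphism $E\cong\cO_J(D)$. We also write $s$ for the resulting section of $E$ over $C-|D|$. The zeros and poles of $\iota s$ on $\tC$ are given by $\sum_wwD$.

\begin{lem}\label{lem:present}
In a simple family every $J$-torsor has a presentation.
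\end{lem}
\begin{proof}
By (T) the torsor has a rational section $s$. Since $J$ is smooth in characteristic zero, the torsor also has a section $s_x$ over the completed local ring at each $x\in\Delta$. Each ratio $s_x/s$ is a local norm by (T). By weak approximation on $\tC$, we can multiply $s$ by a global norm so that it becomes regular along $\Delta$. The zeros and poles of $\iota s$ are then $W$-invariant and lie in $\tU$. As $W$ acts freely there, they have the form $\sum_wwD$.
\end{proof}

\begin{prop}\label{prop:motive}
In any cameral family the locus $\delta=0$ is open, and over it $\cP$ is a Beilinson $1$-motive. For a section $y$ of $\tU$ over this locus, the torsors $\cO_J(\lambda y)$ meet all components of all geometric fibers of $\cP$.
\end{prop}
\begin{proof}
We may assume that the family is generic. We work \'etale locally near a point $s$ with $\delta(s)=0$, and we fix a section $y$ of $\tU$ in $\tC_1$. Both terms of \eqref{eq:delta} vanish at $s$.

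\emph{Step 1: $P$ is separated.} The connected components through $y$ of the fibers of $\tU\to S$ form an open set \cite[15.6.5]{EGA}. So $\Wi$ can only grow near $s$. After shrinking $S$ we have $\Lambda^{\Wi}=\Lambda^{\Wc}$ at every point.

We apply the valuative criterion. Let $R$ be a discrete valuation ring over $S$, with uniformizer $\varpi$ and algebraically closed residue field. Let $E$ be a $J$-torsor on $C_R$ with a section $\sigma$ over the generic fiber. We must show that $E$ is trivial. The section $\iota\sigma$ has an order in $\Lambda$ along each component of the closed fiber of $\tC_R$, and these orders are $W$-equivariant. The order $\lambda$ along the component through $y$ therefore lies in $\Lambda^{\Wi}=\Lambda^{\Wc}$, so it is a cocharacter of $Z$. The section $\lambda(\varpi)^{-1}\sigma$ has all orders zero. It extends over the generic point of the closed fiber, where $J$ is a torus split by $\pi$. Since $C_R$ is normal and $E$ is affine over it, the section extends over all of $C_R$.

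\emph{Step 2: $P^0$ is an abelian scheme.} Choose a compactification of $P^0$ over the henselization of $S$ at $s$ \cite{CLO}. The fiber $P^0_s$ is proper, so it is open and closed in the closed fiber of the compactification. It lifts to an open and closed subspace $P'$. The part of $P'$ outside $P^0$ is proper with empty closed fiber, so it is empty. Thus $P'$ is open and closed in $P^0$ and contains the zero section, which forces $P'=P^0$. After shrinking $S$, then, $A=P^0$ is an abelian scheme \cite[I.1.9]{FC}. By \eqref{eq:delta}, $\delta$ now vanishes on all of $S$.

\emph{Step 3: the components.} The group $\Gamma=P/A$ is \'etale and separated over $S$. So the sections $\cO_J(\lambda y)$ are open and closed in it. By Lemma~\ref{lem:present} they exhaust the geometric generic fiber, because every point of $\tU$ has a $W$-translate in the component of $y$. Every connected component of $\Gamma$ meets the generic fiber. Hence $\Gamma$ is a constant quotient of $\Lambda$.

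\emph{Step 4: local splitting.} Since $A$ is divisible, $P\cong A\times\Gamma$ locally. To split off $BZ$ we use framings, as in \cite{DP}. Torsors $E$ with a trivialization of $\iota E|_y$ form an extension $P^\natural$ of $P$ by the torus $T/Z$, and $\cP=[P^\natural/T]$. This extension splits locally over $\Gamma$. Over $A$ it is given by a section of $A^D\otimes X_*(T/Z)$, which lifts locally to $A^D\otimes\Lambda$. So $P^\natural$ is locally induced from an extension $P^\sharp$ of $P$ by $T$. The homomorphism $P=[P^\sharp/T]\to\cP$ then splits the gerbe.
\end{proof}

\begin{lem}\label{lem:move}
Suppose that $\delta=0$ on $S$, and let $U'\subset U$ be open and dense in every fiber. Let $X$ be the scheme of divisors supported in $U'$, a disjoint union of fiber powers of $\pi^{-1}(U')$. Let $X^{\mathrm{fl}}$ be the open set on which the Abel--Jacobi map $X\to\cP$, $D\mapsto\cO_J(D)$, is flat. Then $X^{\mathrm{fl}}+X\subset X^{\mathrm{fl}}$, and $X^{\mathrm{fl}}\to\cP$ is surjective. In particular, every torsor locally has a presentation supported in $U'$.
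\end{lem}
\begin{proof}
Flatness over $\cP$ is equivalent to flatness over $P$, and it can be checked on geometric fibers. So let the base be an algebraically closed field. Every $T$-bundle on $\tC$ is trivial near the finite set $\pi^{-1}(C-U')$, so it has the form $\cO(D)$ with $D\in X$. The image of $X$ in $P$ is therefore the image of $\Nm$. This image contains $|W|A=A$, and it meets every component by Proposition~\ref{prop:motive}. So $X\to P$ is surjective, over every algebraically closed extension of the base field.

The map is flat at any point above the generic point of $A$, so $X^{\mathrm{fl}}$ is non-empty. Translation gives an automorphism of $P\times X$ over $X$, and this shows that $X^{\mathrm{fl}}\times X\to P$ is flat. Both claims follow.
\end{proof}

\section{Duality for Higgs gerbes}\label{s:duality}

\subsection{Strategy of the proof}

We define the Poincar\'e bundle by generators and relations, on the model of Deligne's pairing of line bundles on a curve \cite[\S1.3]{De}. The definition makes sense over any base and involves no choices. We then have to check that the relations are consistent and that the pairing is perfect. By Section~\ref{s:prym}, both checks reduce to a simple cover in characteristic zero. There they follow from Weil reciprocity and one computation at a ramification point. The idea of recovering a torsor through the Abel--Jacobi map comes from \cite{DP,CZ}.

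\subsection{Local symbols}

In this subsection the family is simple, over a field $k$. Let $K$ and $\tK$ be the rings of rational functions on $C$ and $\tC$. We use $\iota$ to identify $J(K)$ with $T(\tK)^W$. For $y\in\tC$, the tame symbol and the pairing of the lattices give a pairing
\[
(\ ,\ )_y:T(\tK_y)\times\check T(\tK_y)\to k^\times .
\]
We normalize it so that $(h,\check f)_y=(\ord_yh)(\check f(y))$ when $\check f$ is a unit at $y$. Then $(h,\check f)_y=(\ord_y\check f)(h(y))^{-1}$ when $h$ is a unit. Weil reciprocity states that $\prod_y(h,\check f)_y=1$ for global $h$ and $\check f$.

For each $x\in C$, fix a point $\tilde x$ above it, with stabilizer $W_{\tilde x}$. Fix also representatives for $W_{\tilde x}\backslash W$, including $1$. For $u\in T(\tK)$, let $u_x$ be the product of $w(u)$ over these representatives. Then $\Nm u$ is the product of the $W_{\tilde x}$-translates of $u_x$. If $\check f$ is $W$-invariant, then $(w(u),\check f)_{\tilde x}=(u,\check f)_{w^{-1}\tilde x}$. So for $\check f\in\check J(K)$, Weil reciprocity becomes
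\begin{equation}\label{eq:weil}
\prod_{x\in U}(\Nm u,\check f)_{\tilde x}\cdot\prod_{x\in\Delta}(u_x,\check f)_{\tilde x}=1 .
\end{equation}

The next lemma is where roots and coroots are exchanged. A stronger orthogonality statement, for loop groups in characteristic zero, is \cite[Theorem~8.1]{DFP}.

\begin{lem}\label{lem:local}
Let $x\in\Delta$, with $\tilde x\in D_\alpha$.
\begin{itemize}
\item[(i)] For $h\in T(\tK_{\tilde x})$, the section $h\cdot s_\alpha(h)$ of $J$ is regular at $x$ if and only if $\ord h\in\Z\alpha^\vee$.
\item[(ii)] A section $\check f\in\check J(K)$ is regular at $x$ if and only if $(h,\check f)_{\tilde x}=1$ for all such $h$.
\end{itemize}
\end{lem}
\begin{proof}
We use (Q2). Choose a uniformizer $z$ with $s_\alpha z=-z$, and write $h=\lambda(z)h_0$ with $h_0$ a unit. Then
\[
h\cdot s_\alpha(h)=(\lambda+s_\alpha\lambda)(z)\cdot(s_\alpha\lambda)(-1)\cdot h_0\,s_\alpha(h_0).
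\]
This is a unit exactly when $2\lambda=\langle\alpha,\lambda\rangle\alpha^\vee$. In that case $\alpha$ takes the value $(-1)^{\langle\alpha,\lambda\rangle}$ on it at $\tilde x$. This proves (i).

The condition in (ii), applied to constant $h$, says that $\check f$ is a unit. Applied to $h=\alpha^\vee(z)$, it then says that $\alpha^\vee(\check f(\tilde x))=1$. These two conditions imply the others, and they are the conditions (Q2) for $\check G$.
\end{proof}

\subsection{The Poincar\'e bundle}

Now take any cameral family with $\delta=0$. Two presentations are \emph{disjoint} if their supports are. For a divisor $\check D=\sum\check\lambda_jy_j$ on the dual side, and a section $f$ of $J$ near $|\check D|$, put
\[
f(\check D)=\prod_j\check\lambda_j(\iota f(y_j))\in\Gm(S).
\]
Define $\check f(D)$ in the same way.

\begin{prop}\label{prop:recip}
Let $s_1,s_2$ be presentations of $E\in\cP(S)$, with divisors $D_1,D_2$. Let $\check s_1,\check s_2$ be presentations of $\check E\in\check\cP(S)$, with divisors $\check D_1,\check D_2$. Suppose that each $s_i$ is disjoint from each $\check s_j$. Then $f=s_2/s_1$ and $\check f=\check s_2/\check s_1$ satisfy
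\[
f(\check D_2-\check D_1)=\check f(D_2-D_1).
\]
\end{prop}
\begin{proof}
Let $c$ be the right side divided by the left side. First let the family be simple. By (T) we can write $f=\Nm u$. Both $f$ and $\check f$ are regular along $\Delta$, so the second product in \eqref{eq:weil} is $1$ by Lemma~\ref{lem:local}. The first product is $c$. So $c=1$.

In general the claim is local, so we may assume that the family is pulled back from a generic family over a base $S_0$. Let $X$ and $\check X$ be the schemes of all divisors over $S_0$. Adding one divisor to both $D_1$ and $D_2$, disjoint from the $\check D_j$, does not change $c$. By Lemma~\ref{lem:move} we may thus assume that $D_1\in X^{\mathrm{fl}}$, and similarly that $\check D_1\in\check X^{\mathrm{fl}}$. Then $c$ is pulled back from a function on an open subspace of
\[
(X^{\mathrm{fl}}\times_\cP X)\times_{S_0}(\check X^{\mathrm{fl}}\times_{\check\cP}\check X).
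\]
This space is flat over $S_0$, so it suffices to show that $c=1$ on its geometric generic fiber.

On that fiber, Weil reciprocity in families \cite[\S1.3]{De}, applied to $\iota f$ and $\iota\check f$ on $\tC$, gives $c^{|W|}=1$. As the characteristic is zero, $c$ is locally constant. It equals $1$ at closed points by the simple case.
\end{proof}

Define a line bundle $\langle E,\check E\rangle$ on $S$ as follows. It has a local generator $\langle s,\check s\rangle$ for each disjoint pair of presentations. If $D$ and $\check D$ are the divisors of $s$ and $\check s$, the relations are
\begin{equation}\label{eq:rel}
\langle s',\check s\rangle=(s'/s)(\check D)\,\langle s,\check s\rangle,\qquad
\langle s,\check s'\rangle=(\check s'/\check s)(D)\,\langle s,\check s\rangle .
\end{equation}
Disjoint pairs exist locally by Lemma~\ref{lem:move}. Two pairs $(s_1,\check s_1)$ and $(s_2,\check s_2)$ are linked through $(s,\check s_1)$ and $(s,\check s_2)$, for any $s$ disjoint from both $\check s_i$. The resulting transition function is independent of $s$ by Proposition~\ref{prop:recip}. The cocycle condition follows by using one $s$ for three pairs. So $\langle E,\check E\rangle$ is well defined, and it commutes with base change.

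The map $\langle s_1s_2,\check s\rangle\mapsto\langle s_1,\check s\rangle\otimes\langle s_2,\check s\rangle$ respects \eqref{eq:rel}, and so does its analogue in the second variable. On generators one sees that these maps commute with each other and with the associativity and commutativity constraints. We obtain two homomorphisms, transposes of each other:
\[
\ell:\cP\to\check\cP^D,\qquad\check\ell:\check\cP\to\cP^D .
\]

\subsection{Proof of global duality}

\begin{lem}\label{lem:ff}
For a simple family over $k$, the functor $\check\ell$ is fully faithful on $k$-points.
\end{lem}
\begin{proof}
Let $\tau$ be a multiplicative trivialization of the line bundle $\langle-,\check E\rangle$ on $\cP$. We must show that it comes from a unique global section of $\check E$. Choose a presentation $\check s$ with divisor $\check D$. For $y\in\tU$ not above $|\check D|$, define $\check f(y)$ by
\[
\tau(\cO_J(\lambda y))=\lambda(\check f(y))\,\langle1,\check s\rangle\qquad(\lambda\in\Lambda),
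\]
where $1$ is the tautological presentation.

The divisors $\lambda y+\lambda'y$ and $(\lambda+\lambda')y$ define the same torsor with the same rational section. So do $\lambda y$ and $(w\lambda)(wy)$. Hence $\check f$ is a $W$-equivariant morphism to $\check T$, that is, a section of $\check J$ over $U-|\check D|$. By \eqref{eq:rel}, the rational section $\sigma=\check f\check s$ of $\check E$ does not depend on $\check s$. Moving $\check s$ shows that $\sigma$ is regular on all of $U$. By multiplicativity,
\begin{equation}\label{eq:tau}
\tau(E)=\check f(D)\,\langle s,\check s\rangle
\end{equation}
for every presentation $s$ of a torsor $E$ whose divisor $D$ is disjoint from $\check D$.

We claim that $\sigma$ is regular at each $x\in\Delta$. Take $h$ as in Lemma~\ref{lem:local}(ii). By weak approximation, choose $u\in T(\tK)$ such that $u/h$ has the value $1$ at $\tilde x$, and $u$ has the value $1$ at all other points over $\Delta\cup|\check D|$. By Lemma~\ref{lem:local}(i), $f=\Nm u$ is regular along $\Delta\cup|\check D|$. So $f$ is a presentation of the trivial torsor, disjoint from $\check s$. Let $D$ be its divisor.

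Apply \eqref{eq:tau} to the presentations $1$ and $f$ of the trivial torsor. Together with \eqref{eq:rel} this gives $\check f(D)f(\check D)=1$. The zeros and poles of $\check f$ on $\tU$ are $-\sum_ww\check D$, so this expression is the first product in \eqref{eq:weil}. The second product is $(h,\check f)_{\tilde x}$, which must therefore be $1$. The claim now follows from Lemma~\ref{lem:local}(ii).

So $\sigma$ is a global section. By \eqref{eq:tau} it induces $\tau$ at all $k$-points, hence everywhere, since $\cP$ is smooth. Conversely, if $\tau$ is induced by a global section, then the construction returns that section. This gives uniqueness.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
We show that $\ell$ and $\check\ell$ are isomorphisms. By Lemma~\ref{lem:lift} and Proposition~\ref{prop:motive}, we may assume that the family is generic with $\delta=0$. Both sides are then Beilinson $1$-motives over a connected regular base. So we may pass to the geometric generic fiber, which is simple.

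Lemma~\ref{lem:ff} applies to $\check\ell$, and by symmetry to $\ell$. It shows that $\check Z\to\Gamma^\wedge$ and $Z\to\check\Gamma^\wedge$ are bijective on points. In characteristic zero they are therefore isomorphisms. Their Cartier duals $\Gamma\to X^*(\check Z)$ and $\check\Gamma\to X^*(Z)$ are the maps on components, so these are isomorphisms too. The lemma also shows that $\check A\to A^D$ and $A\to\check A^D$ are injective on points. So $\dim A=\dim\check A$, and both maps are isomorphisms. Thus $\ell$ and $\check\ell$ are isomorphisms.

It remains to compare the operators. Let $F$ be a $T$-bundle on $\tC$. Locally it has a rational section $t$ identifying it with some $\cO(D)$, where $D$ is disjoint from a given $\check s$. Consider the assignment
\[
\langle\Nm t,\check s\rangle\longmapsto\langle t,\iota\check s\rangle ,
\]
with values in Deligne's pairing $\langle F,\iota\check E\rangle_{\tC/S}$ for the flat proper curve $\tC$. Multiplying $t$ by a function $u$ multiplies both sides by $u(\sum_ww\check D)=(\Nm u)(\check D)$. Multiplying $\check s$ by $\check f$ multiplies both sides by $\check f(D)$. So the assignment is a bimultiplicative isomorphism
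\begin{equation}\label{eq:hecke}
\langle\Nm F,\check E\rangle\cong\langle F,\iota\check E\rangle_{\tC/S}.
\end{equation}
For $F=\lambda(\cO(y))$ the right side is $\lambda(\iota\check E)|_y$. Hence $\ell$ intertwines $\mathsf{Trans}^{\lambda,y}$ with $\mathsf{Tens}^{\lambda,y}$.
\end{proof}

\subsection{Failure of duality when $\delta>0$}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By Lemma~\ref{lem:delta}, Proposition~\ref{prop:motive} and Theorem~\ref{thm:B}, only one implication is left. Suppose that there is some isomorphism $\cP\cong\check\cP^D$ over an algebraically closed field $k$. We may take $k$ uncountable. We show that both terms of \eqref{eq:delta} vanish.

The degree of $\iota\check E$ on a fixed irreducible component of $\tC$ is a homomorphism $\check P\to\check\Lambda$. Its image contains $\sum_{w\in\Wi}w\check\lambda$ for every $\check\lambda$. So the automorphism group $\op{Hom}(\check P,\Gm)$ of $\check\cP^D$ contains a torus of dimension $\rk\Lambda^{\Wi}$. This group is isomorphic to $Z$, which has dimension $\rk\Lambda^{\Wc}$. Hence the second term vanishes.

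Next put $A'=\op{Jac}(\tC^\nu)\otimes\check\Lambda$. The map $\iota$, followed by a retraction of $\op{Pic}(\tC^\nu)$ onto $\op{Jac}(\tC^\nu)$, gives a homomorphism $\check P\to A'$. Consider
\[
\op{Ext}^1(A',\Gm)\to\op{Ext}^1(\check P,\Gm)\to\op{Ext}^1(\check P^0,\Gm).
\]
The second arrow is injective, since $k^\times$ is divisible. The composite is surjective. Indeed, $\check A\to A'$ has finite kernel, and the connected linear part of $\check P^0$ has no non-trivial extension by $\Gm$. So the first arrow is surjective.

The group $\op{Ext}^1(\check P,\Gm)$ is the kernel of the map from isomorphism classes in $\check\cP^D(k)$ to $X^*(\check Z)$. Therefore the homomorphism $(A')^D\to\check\cP^D\cong\cP\to P$ has countable cokernel on $k$-points. Its image is an abelian subvariety, and it must be all of $P^0$. Hence the first term vanishes.
\end{proof}

\section{Extensions and refinements}\label{s:ext}

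\subsection{Existence of dual fibers}

Let $k$ be algebraically closed of characteristic $p\ge0$. We first show that a general arc through a general point of the discriminant contributes nothing to $\delta$.

\begin{lem}\label{lem:jets}
There is a closed subset $\Sigma$ of codimension at least $2$ in the tangent bundle of $\cS_k$, lying over $\fD$, with the following property. Let $\op{Spec}k[[t]]\to\cS_k$ be an arc that is not contained in $\fD$, and whose tangent vector is not in $\Sigma$. Then the Artin conductor of $\Lambda_\Q$ along the arc equals the order of the discriminant.
\end{lem}
\begin{proof}
The points of $\mu^{-1}(\cS_k)=N^-\times V_{0,k}$ that lie on two distinct root hyperplanes have codimension at least $2$. We put all tangent vectors at their images into $\Sigma$. Let $z$ be any other point of $\fD$, and let $(n,v)$ lie above it. It suffices to construct $\Sigma$ over an \'etale neighborhood of $z$.

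\emph{The root system.} Put $\Phi_v=\{\alpha:d_\alpha(v)=0\}$. The forms $d_\alpha$ for $\alpha\in\Phi_v$ are non-zero and proportional over $k$. So for $\beta\ne\pm\alpha$ in $\Phi_v$, the determinant $4-d_\alpha(h_\beta)d_\beta(h_\alpha)$ vanishes in $k$. It lies in $\{1,2,3,4\}$, so this is possible only for $p=2,3$. If $p=3$, then $d_\alpha(h_\beta)d_\beta(h_\alpha)=1$ for all such pairs, and $\Phi_v$ has type $A_1$ or $A_2$. If $p=2$, then $d_\alpha\pm d_\beta$ vanishes modulo $2$. It cannot be a root, so $\alpha$ and $\beta$ are orthogonal. In all cases $\Phi_v$ has type $A_1^m$ or $A_2$. Let $W_v$ be its Weyl group.

\emph{The local cover.} Let $X$ be the strict henselization at $z$ of the $\Z_G$-scheme $\cS$. Let $Y$ be the component through $(n,v)$ of the cover of $X$. Both schemes are regular, and $W_v$ acts on $Y$. In codimension one, $Y\to X$ ramifies only at the generic points of the $D_\alpha$ with $\alpha\in\Phi_v$. These points have characteristic zero and inertia $\{1,s_\alpha\}$. So $Y/W_v=X$ by purity of the branch locus, and the different of $Y/X$ is generated by $d=\prod_{\alpha\in\Phi_v^+}d_\alpha$.

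Some $\cO_X$-linear form on $\cO_Y$ sends $1$ to $1$. Hence $\op{Tr}(f/d)=1$ for some $f\in\cO_Y$. The divided differences $\partial_\alpha=(1-s_\alpha)/d_\alpha$ preserve $\cO_Y$, by Proposition~\ref{prop:J}(a). In terms of them, $\op{Tr}(f/d)$ equals $\partial_1\cdots\partial_mf$ in type $A_1^m$, and $\partial_1\partial_2\partial_1f$ in type $A_2$.

In type $A_1^m$ put $y_j=(\prod_{i\ne j}\partial_i)f$. Its orbit is $\{y_j,\ y_j-d_j\}$. In type $A_2$ put $y_1=\partial_2\partial_1f$. Its orbit is $\{y_1,\ y_1-d_1,\ y_1-d_1-d_2\}$. Let $F_j\in\cO_X[y]$ be the monic polynomial whose roots form the orbit of $y_j$. The product of the discriminants of the $F_j$ is an equation for $\fD$.

The roots give a map from $Y$ to the fiber product of the splitting schemes of the $F_j$. Both sides are finite and flat of degree $|W_v|$ over $X$. The map is an isomorphism in codimension one, since $\fD$ is reduced and its generic points have characteristic zero. So it is an isomorphism. In particular $Y$ is faithfully flat over each hypersurface $\{F_j=0\}$. After we spread out to an \'etale neighborhood of $z$, these hypersurfaces are therefore smooth over $\Z_G$.

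\emph{The arcs.} Put a tangent vector $\xi$ at a point $z'$ of this neighborhood into $\Sigma$ if, for some $j$, the derivative of $F_j$ along $\xi$ vanishes at a multiple root of $F_j(z')$. This condition is closed, and it forces $z'\in\fD$. By smoothness it defines a finite union of hyperplanes in each tangent space. So it has codimension at least $2$.

Along an arc whose tangent vector avoids $\Sigma$, each ring $k[[t]][y]/(F_j)$ is regular. By the conductor--discriminant formula \cite[VI~\S2]{Se}, the order of the discriminant of $F_j$ is then the conductor of the permutation representation on its roots. Up to trivial summands, the restriction of $\Lambda_\Q$ to $W_v$ is the sum of these representations.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Twisting $\cS$ by $L^{1/2}$ through \eqref{eq:contract} gives the vector bundle $\bigoplus_{i\ge0}V_{-i}\otimes L^{i+1}$. Each of its sections defines a point of $\cB$.

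The line bundle $L$ is globally generated, and the map it defines is separable onto its image. This includes the hyperelliptic case, since an inseparable double cover of $\mathbb P^1$ is rational. So at all but finitely many points $x$, the sections of $L$ generate the $1$-jets. The same then holds for all positive powers of $L$.

At each such $x$, the sections whose $1$-jet lies in $\Sigma$ have codimension at least $2$. (We use finitely many local trivializations of $L^{1/2}$ and of the tangent bundle of $C$.) So a general section avoids $\Sigma$ at all these points at once. It also avoids $\fD$ at the finitely many remaining points, and it is not contained in $\fD$. By Lemma~\ref{lem:jets} it has $\delta=0$.
\end{proof}

\subsection{Regularity is automatic}

We defined the Hitchin map only on regular Higgs bundles. The next result shows that over $\cB^\ab$ these make up the whole Hitchin fiber.

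\begin{prop}\label{prop:allreg}
Let $b$ be a geometric point of $\cB^\ab$. Let $(E,\varphi)$ be a Higgs bundle which, on a dense open subset of $C$, is regular and lies over $b$. Then $\varphi$ is regular everywhere.
\end{prop}
\begin{proof}
Fix $x\in C$ and a local coordinate $t$. Let $\gamma\in V[[t]]$ represent the Hitchin section at $b$ near $x$. Let $I\subset G[[t]]$ be the preimage of $B$, and put $V_I=V_{\ge0}+tV[[t]]$. We may assume that $\gamma\in V_I$. Consider the affine Springer fiber
\[
\cF=\{gI\in G((t))/I\ :\ g^{-1}\gamma\in V_I\}.
\]
By (T), $(E,\varphi)$ is generically isomorphic to the Hitchin section. So $\mu^{-1}(\varphi(x))$ embeds in $\cF$. It is therefore enough to show that every point of $\cF$ is isolated.

We begin with the point $I$. Suppose that a smooth connected curve $Y$ maps non-constantly to $\cF$ and passes through $I$. After shrinking $Y$, all the $g^{-1}\gamma$ are regular at $t=0$. So $Y$ has infinite image in $G((t))/G[[t]]$. Modifying the Hitchin section at $x$ gives a family of regular Higgs bundles over $Y$. They all lie over $b$, because $\fc$ has finite diagonal. So they correspond to $J$-torsors $E_y$ trivialized off $x$, and for one $y$ the trivialization extends over $x$.

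The orders of the induced trivialization of $\iota E_y$ on $\tC^\nu$ are constant in $y$, so they vanish. The map $P^0\to\op{Jac}(\tC^\nu)\otimes\Lambda$ has finite kernel by Lemma~\ref{lem:delta}, so every $E_y$ is trivial. Its trivialization off $x$ is then a section of $J$ with no zeros or poles on $\tC^\nu$. Such a section is an element of $T^{\Wi}$, well defined modulo $Z$, and it determines the modification. But $Z$ has finite index in $T^{\Wi}$, since $\delta=0$. This contradiction shows that $I$ is isolated.

We reach the other points by the method of Kazhdan and Lusztig \cite[\S4]{KL}. Let $s$ be a simple affine reflection, with parahoric subgroup $I_s$. The lattice $V_s=V_I+sV_I$ is stable under $I_s$, and $V_I$ has codimension one in it. So $\cF$ is cut out by one equation in a $\mathbb P^1$-bundle over $\{gI_s:g^{-1}\gamma\in V_s\}$. Suppose that one point of $\cF$ in a fiber of this bundle is isolated. Then the equation is non-zero on that fiber, and the image of the fiber is isolated by Krull's principal ideal theorem. So all points of $\cF$ in that fiber are isolated.

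Now let $gI$ be isolated, and write another point of $\cF$ as $gwI$, with $w$ in the extended affine Weyl group. If $w$ has length zero, right multiplication by $w$ preserves $\cF$, so $gwI$ is isolated. Otherwise choose $s$ such that $sw$ is shorter than $w$. Then $V_I\cap wV_I\subset sV_I$, so $gsI$ lies in $\cF$ and is isolated. We conclude by induction on the length.
\end{proof}

\subsection{Derived categories and Hecke eigensheaves}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
In the integral transform, the push-forward is taken, locally on the base, as a direct sum over connected components. It then commutes with base change. By descent we may assume that $\check\cP=BZ\times A\times\Gamma$.

By Theorem~\ref{thm:B} the kernel is the universal line bundle on $\check\cP\times\check\cP^D$. So the transform is a composite of three partial transforms, as in Arinkin's appendix to \cite{DP08}. One is Mukai's equivalence for an abelian scheme \cite{La}. The other two identify representations of a diagonalizable group with modules graded by its characters. All three are equivalences over any base. The eigensheaf property follows from \eqref{eq:hecke} and the multiplicativity of $\langle-,\check E\rangle$.
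\end{proof}

\subsection{Symplectic groups in characteristic two}\label{ss:other}

We first explain why $2$ had to be inverted for $\check G=Sp_{2n}$. The element $e$ is a single Jordan block. Since $\cS$ contracts to $e$ and meets every regular orbit, a regular $\varphi\in\mathfrak{sp}_{2n}$ is a cyclic endomorphism. Its centralizer therefore consists of the polynomials $f(\varphi)$ with $f(\varphi)f(-\varphi)=1$. In characteristic $2$ this group is killed by $2$. So is its group of torsors, which thus contains no abelian variety of positive dimension.

The obstruction comes from the coefficients of the Higgs field. Let $G'$ be any split reductive group with the same adjoint group as $G$. Then $\op{Lie}(G')^*$ is a $G$-module, and $\op{Lie}(\check G')$ is a $\check G$-module. Both satisfy (V1)--(V3), with the same root datum in (V2). We used nothing else about $V$. So Theorems~\ref{thm:A}--\ref{thm:D} hold over $\Z_{G'}$ for $G$-Higgs bundles and $\check G$-Higgs bundles with these coefficients.

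If $G'$ is simply connected, then $\Z_{G'}=\Z$. In this form the duality holds for every pair of Langlands dual groups over every base scheme.

\appendix
\section{Appendix: Regular elements in all characteristics}

We prove Proposition~\ref{prop:reg}. Points are taken over an algebraically closed field. Parts (ii) and (iii) are proved over all of $\Z$. For the adjoint representation, the bound on centralizers in (iii) is known by a theorem of Keny \cite{Ke}. We give an argument that covers the coadjoint representation as well. It uses Peterson's variety \cite{Ko96}.

\medskip

\emph{The fiber over $e$.} Write a point of $G/B$ as $nwB$, with $n\in N\cap wN^-w^{-1}$. Suppose that $w^{-1}n^{-1}e\in V_{\ge0}$. Since $n^{-1}e\in e+V_{\ge2}$, the element $w^{-1}$ keeps all simple roots positive, so $w=1$. Thus $\mu^{-1}(e)$ is a single point. In each characteristic, $\mu$ is a proper map between smooth irreducible varieties of the same dimension. It follows that $\mu$ is surjective, and that it is finite and flat over the open set $V^\reg$.

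\medskip

\emph{Proof of \textup{(i)}.} By (V2) and induction on the height, the action map $N\times V_0^\rs\to V_0^\rs+V_{>0}$ is an isomorphism. Hence $\nu^{-1}(V_0^\rs)=G/T\times V_0^\rs$, and $W$ acts freely on this scheme over $V$.

Let $v\in V_0^\rs$, and take $nwB$ as above with $n\ne1$. If $\alpha$ is a root of least height occurring in $n$, then $n^{-1}v$ has a non-zero component along $e_\alpha$. As $w^{-1}\alpha<0$, the point $nwB$ is not in $\mu^{-1}(v)$. So this fiber is a single $W$-orbit. The degree of $\mu$ can be computed at the generic point, in characteristic zero, and so it is $|W|$. This proves (i).

\medskip

\emph{Proof of \textup{(ii)}.} Consider the points of $\cS$ whose fiber lies in the open cell $N^-B/B$. They form an open set that contains $e$ and is stable under \eqref{eq:contract}. So they form all of $\cS$. These fibers are proper and affine, hence finite. Since $N^-$ preserves $\cS$ and $\cS\cap V_{\ge0}=e+V_0$, we get $\mu^{-1}(\cS)=N^-\times(e+V_0)$.

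\medskip

\emph{Proof of \textup{(iii)}.} Let $l$ be the number of simple roots, and let $x$ be regular. The variety
\[
\mathcal Y=\{gB^-\in G/B^-\ :\ g^{-1}x\in V_{\le1}\}
\]
is the zero locus of a section of a vector bundle of rank $\dim G/B^--l$. So all its components have dimension at least $l$. The coordinates of $g^{-1}x$ along the simple roots are sections $q_1,\dots,q_l$ of line bundles on $\mathcal Y$. Their common zero set is $\{gB^-:g^{-1}x\in V_{\le0}\}\cong\mu^{-1}(x)$, which is finite and non-empty.

Let $Y$ be a component of $\mathcal Y$ through one of these zeros. By Krull's theorem, $\dim Y$ is at most the number of $q_i$ that do not vanish identically on $Y$. Hence $\dim Y=l$, and there is a point $gB^-\in Y$ at which all the $q_i$ are non-zero. After changing $g$ by an element of $T$, we have $x'=g^{-1}x\in\cS$.

The reduced identity component of the centralizer $G_x$ preserves $Y$. Its stabilizer at $gB^-$ is conjugate into the centralizer of $x'$ in $B^-$. An element of this last group lies in $Z(G)N^-$, because it fixes $e$ modulo $V_{\le0}$. By (ii), the centralizer of $x'$ in $N^-$ acts freely on the finite set $\mu^{-1}(x')$, so it is finite. Therefore
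\[
\dim G_x\le l+\dim Z(G)=r .
\]

We have shown that every regular element is conjugate into $\cS$. By (ii), every point of $\tV^\reg$ is then conjugate to a point $[1,e+v]$. So the map in (iii) is surjective. Its fibers are cosets of centralizers in $B$, so they have dimension at most $r$. This is the difference between the dimensions of its smooth source and its smooth target. Hence the map is flat. \qed

\end{document}
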